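\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{notation}[thm]{Notation}
\newtheorem{step}{Step}[thm]
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\slp}{sl}
\newcommand{\sE}{\mathcal E}
\newcommand{\sF}{\mathcal F}
\newcommand{\sG}{\mathcal G}
\newcommand{\sO}{\mathcal O}
\newcommand{\sQ}{\mathcal Q}
\newcommand{\sS}{\mathcal S}
\newcommand{\sT}{\mathcal T}
\newcommand{\sV}{\mathcal V}
\newcommand{\sX}{\mathcal X}
\newcommand{\sY}{\mathcal Y}
\newcommand{\bQ}{\mathbb Q}
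\newcommand{\bR}{\mathbb R}
\newcommand{\bG}{\mathbf G}
\newcommand{\Fp}{\overline{\mathbb F}_p}

\title[Non-vanishing in positive characteristic]{The non-vanishing conjecture holds for nef canonical divisors in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety, of any dimension, over an algebraically closed field of characteristic $p>0$. We show that if $K_X$ is nef, then a positive multiple of $K_X$ has a non-zero section, and that if $-K_X$ is nef, then it is numerically equivalent to an effective $\bQ$-divisor. We also obtain Kawamata's theorem for minimal varieties: if $K_X$ is nef and $\kappa(X)=0$, then the Albanese morphism is surjective.

All three statements hold for strongly $F$-regular pairs. There is no restriction on $p$, on uniruledness or on the fibers of any fibration. We use neither higher dimensional resolution of singularities nor the minimal model program.
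\end{abstract}
\maketitle

\section{Introduction}

\emph{The ground field $k$ is algebraically closed of characteristic $p>0$.}

Classification theory predicts that numerical conditions on the canonical divisor have geometric consequences. Two basic predictions are the following:
\begin{itemize}
\item a nef canonical divisor has an effective multiple, and so has a nef anti-canonical divisor up to numerical equivalence;
\item a variety with $\kappa(X)=0$, or with $-K_X$ nef, maps onto its Albanese variety.
\end{itemize}

Ejiri and Patakfalvi proved the second prediction in characteristic $p$ for $-K_X$ nef \cite{EP23}. Fan and Zhang then showed that the Albanese morphism is locally trivial after an isogeny, and that $K_X\equiv0$ implies $K_X\sim_\bQ0$ \cite{FZ26}. For $\kappa(X)=0$ the prediction is Kawamata's theorem in characteristic zero \cite{Kaw81}. In characteristic $p$, Hacon, Patakfalvi and Zhang proved it when $\kappa_S(X)=0$ or when the Albanese morphism is generically finite \cite{HPZ19}.

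For $K_X$, the first prediction is the non-vanishing conjecture for minimal models. In characteristic zero it was recently proved, together with abundance, by OpenAI \cite{Ope26a}; see also \cite{Ope26b,CP26,HJL26}. Those proofs rely on good minimal models in lower dimensions. In characteristic $p$, non-vanishing for threefolds with $p>5$ is due to Xu and Zhang \cite{XZ19}, and abundance for threefolds with $p>42$ to Bernasconi, Witaszek and Xu \cite{BWX26}. In higher dimensions, an induction must deal with non-reduced general fibers, with uniruled minimal varieties, and with the failure of subadditivity of the Kodaira dimension \cite{CEKZ21}.

\subsection{Smooth case of the main result}

\begin{thm}[\scshape Smooth case of Theorem \ref{thm:main}]\label{thm:smooth}
Let $X$ be a smooth projective variety.
\begin{enumerate}
\item If $K_X$ is nef, then $H^0(X,mK_X)\neq0$ for some $m>0$.
\item If $-K_X$ is nef, then $-K_X\equiv D$ for an effective $\bQ$-divisor $D$.
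\item If $K_X$ is nef and $\kappa(X)=0$, then $X\to\Alb(X)$ is surjective.
\end{enumerate}
\end{thm}

It is asked in \cite{HPZ19} whether $\kappa$ and $b_1$ characterize abelian varieties birationally. We obtain the answer for minimal varieties.

\begin{cor}\label{cor:abelian}
Let $X$ be a smooth projective variety with $K_X$ nef and $\kappa(X)=0$. Then $b_1(X)\le2\dim X$, and equality holds exactly when $X$ is an abelian variety.
\end{cor}

\subsection{Singularities and other nef divisors}
In a pair $(X,\Delta)$, the $\bQ$-divisor $\Delta$ is effective and $K_X+\Delta$ is $\bQ$-Cartier. The index may be divisible by $p$.

\begin{thm}\label{thm:main}
Let $(X,\Delta)$ be a projective strongly $F$-regular pair.
\begin{enumerate}
\item\label{itm:nv} {\scshape Non-vanishing.} If $K_X+\Delta$ is nef, then $\kappa(K_X+\Delta)\ge0$.
\item\label{itm:cp} {\scshape Campana--Peternell inequality.} If moreover $H$ is an effective Cartier divisor on a birational model of $X$, and $m(K_X+\Delta)-H$ is pseudo-effective for some $m>0$, then $\kappa(K_X+\Delta)\ge\kappa(H)$.
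\item\label{itm:alb} {\scshape Albanese morphism.} If $K_X+\Delta$ is nef and $\kappa(K_X+\Delta)=0$, then $X\to\Alb(X)$ is surjective.
\item\label{itm:num} {\scshape Numerical non-vanishing.} Let $L$ be a nef $\bQ$-Cartier divisor such that $L-(K_X+\Delta)$ is nef. If $X$ is $\bQ$-factorial, then $L$ is numerically equivalent to an effective $\bQ$-divisor. If $k=\Fp$, then $\kappa(L)\ge0$.
\end{enumerate}
\end{thm}

Point \eqref{itm:num} applies to $L=-(K_X+\Delta)$ when this is nef, and to every nef divisor when $K_X+\Delta\equiv0$. It is a positive characteristic form of the conjecture of Han and Liu \cite{HL20}. For the conjecture behind point \eqref{itm:cp}, see \cite{Sch22}. We do not prove semi-ampleness, and we do not treat canonical divisors that are only pseudo-effective.

\subsection{Outline of the argument}
Let $L$ be as in point \eqref{itm:num}, and call $\nu(L|_V)/\dim V$ the slope of a subvariety $V$. Starting with the nef reduction, we build a tower of fibrations, each generated by subvarieties $G$ of minimal slope. The tower ends when the induced nef class is big. There are three main points.

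\begin{enumerate}
\item \emph{The cotangent sheaf of each $G$ is strongly semistable of degree zero} for a suitable degree function (Section \ref{sec:bases}). Here $F$-regularity enters. As in \cite{EP23}, we use the trace map of the total space, so the fibers may be arbitrarily singular. Foliations remove the inseparability.
\item \emph{On $G$, a pseudo-effective class bounded by a multiple of $L$ contains an effective divisor of comparable degree} (Section \ref{sec:technical}). We use a Frobenius determinant on a $\mathbb G_m$-bundle over $G\times G$. This construction, and the idea of estimating the determinant along the diagonal, are due to OpenAI \cite{Ope26a,Ope26b}; see also \cite{HJL26}. We combine it with a replacement for the differentiation lemma of \cite{EKL95} and with a doubling argument. If $G$ has many self-correspondences, we use an algebraic group instead (Section \ref{sec:sym}).
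\item \emph{Divisors found on $G$ can be subtracted on the total space}, by means of Wronskians (Sections \ref{sec:wronskian} and \ref{sec:descent}). So pseudo-effective classes descend along the tower.
\end{enumerate}

This gives numerical effectivity. To obtain sections of multiples of $K_X+\Delta$, we run the descent on a spreading of $X$ over $\Fp$.

\section{Notations and definitions}

Until Section \ref{sec:proof} the field $k$ is uncountable, and we enlarge it when convenient. Varieties are normal and projective, but subvarieties need not be normal. We write $q=p^e$, and $F^e$ for the absolute Frobenius. Unless stated otherwise, $A$ is an ample Cartier divisor. Pull-backs are usually omitted from the notation.

A \emph{model} of $X$ is a variety with a birational morphism to $X$. A \emph{fibration} is a dominant rational map $X\dashrightarrow Y$ with $k(Y)$ algebraically closed in $k(X)$. The \emph{fiber} of a dominant map is the normalization of a reduced component of its geometric generic fiber. A subvariety is \emph{moving} if it passes through a very general point. It then belongs to a covering family $\sV\to B$, which we can cut down so that $\sV\to X$ is generically finite. A \emph{general curve} is the fiber of a covering family of curves.

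For $\bR$-Weil divisors, $N\le N'$ means that $N'-N+\eta A$ is $\bR$-linearly equivalent to an effective divisor for all $\eta>0$. For coefficientwise inequalities we use the word ``contains''. A \emph{nef class over $X$} is a nef $\bQ$-Cartier divisor on a model. We compare it with Weil divisors on $X$ through its push-forward. Upper bounds by Cartier divisors may equivalently be tested on the model.

Let $L$ be a nef $\bQ$-Cartier divisor of numerical dimension $\nu=\nu(L)$. We write $N\preceq L$ if $N\le cL$ for some $c$, and call $N$ \emph{small} if $\pm N\preceq L$. The real span of the small Cartier divisors is denoted by $\sS(L)$.

We use the following standard facts, where $n=\dim X$; see \cite{Laz04}.
\begin{itemize}
\item[(F1)] Intersection numbers of nef classes are monotone for $\le$. If $H,P$ are nef and $P$ is big, then $H\le n\frac{H\cdot P^{n-1}}{P^n}P$ (Siu). Taking $P=rL+A$ shows that, for $H$ nef and $\nu<n$, the conditions $H\preceq L$, $H\cdot L^\nu A^{n-\nu-1}=0$ and $\nu(L+H)=\nu$ are equivalent.
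\item[(F2)] For a big $\bQ$-Weil divisor $P$ there are ample classes $P'\le P$ over $X$ with $P'^n$ arbitrarily close to $\vol(P)$ \cite{Tak07,LM09}. If $H,P'\le P$ are nef classes over $X$ and $\vol(P)\le bP'^n$, then $H\le2^nbP'$. This follows from (F1) and $(H+P')^n\le2^n\vol(P)$.
\item[(F3)] Let $W\not\subseteq\operatorname{Sing}X$ be a codimension $c$ component of the base locus of a subsystem of $|H|$, with $H$ nef. If all members have multiplicity at least $t$ along $W$, then $t^cW\cdot\beta\le H^c\cdot\beta$ for every product $\beta$ of nef classes (B\'ezout).
\item[(F4)] If $X\to Y$ has fiber $X_0$ and $M$ is nef on $Y$, then $\nu(L+M)\ge\nu(L|_{X_0})+\nu(M)$.
\item[(F5)] An $\bR$-Cartier divisor is pseudo-effective if and only if it is non-negative on all general curves \cite[Theorem 2.22]{FL17}.
\end{itemize}

\begin{lem}\label{lem:hodge}
Let $0<\nu<n$, and let $A$ be nef and big. Let $H_j$ be nef classes over $X$ with $L/2\le H_j\le cL+A/j$. For every Cartier divisor $D$ on a model,
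\[
\lim_{j\to\infty}\frac{D\cdot H_j^\nu A^{n-\nu-1}}{H_j^\nu A^{n-\nu}}=\frac{D\cdot L^\nu A^{n-\nu-1}}{L^\nu A^{n-\nu}}.
\]
\end{lem}

\begin{proof}
For $0\le i<\nu$ consider the form $x\cdot y\cdot L^iH_j^{\nu-1-i}A^{n-\nu-1}$ on the span of $L,H_j,A,D$. By the Hodge index theorem, any limit of these forms has at most one positive eigenvalue. In the limit $L$ and $H_j$ are isotropic and orthogonal, and they pair positively with $A$. So they are proportional modulo the kernel. Hence the factors $H_j$ can be replaced by $L$ one at a time.
\end{proof}

\begin{defn}
The \emph{slope} of a positive dimensional subvariety $V$ is $\sigma(V)=\nu(L|_V)/\dim V$. We call $(X,L)$ \emph{semistable} (resp.\ \emph{stable}) if $\sigma(V)\ge\sigma(X)$ (resp.\ $>$) for all moving $V\subsetneq X$. We say that $L$ has \emph{maximal nef dimension} if it is positive on all moving curves.

Let $T(P)$ be the supremum of the multiplicities, at a very general point, of effective divisors $\bQ$-linearly equivalent to $P$. We call $(X,L)$ \emph{rigid} if $T(rL+A)=o(r)$.
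\end{defn}

\section{Wronskians}\label{sec:wronskian}

Let $\partial^\alpha$ be the Hasse derivatives for a separating transcendence basis of $k(X)$ over a subfield. By Eisenstein's theorem on Taylor coefficients of algebraic functions, $\partial^\alpha$ maps $\sO_X$ to $\sO_X(|\alpha|\Sigma)$ for a fixed divisor $\Sigma$, and it lowers any fixed divisorial valuation by $O(|\alpha|)$.

\begin{lem}\label{lem:rigid}
If $(X,L)$ is semistable and $\sigma(X)<1$, then it is rigid.
\end{lem}

\begin{proof}
Otherwise there are $\Gamma_i\sim_\bQ L+o(1)A$ whose multiplicities at a very general point $x$ are bounded away from zero. Let $w$ be maximal such that, along a subsequence, $\Gamma_i$ has multiplicity at least $2t>0$ along a $w$-dimensional $W_i\ni x$. Along larger subvarieties through $x$, the multiplicities are at most $\delta_i$, where $\delta_i\to0$.

Differentiate an equation of $m\Gamma_i$ up to order $\delta_im$. This gives a subsystem of $|m(L+o(1)A)|$ having $W_i$ as a base component of multiplicity at least $tm$. Put $c=n-w$. By (F3), $L^jA^{w-j}\cdot W_i\to0$ for $j>\nu-c$. These numbers are discrete, so $0\le\nu(L|_{W_i})\le\nu-c$ for $i\gg0$. As $\nu<n$, this gives $w>0$ and $\sigma(W_i)<\sigma(X)$, a contradiction.
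\end{proof}

We write $\langle\ \rangle$ for the Deligne pairing. It is nef if its entries are nef.

\begin{lem}\label{lem:wronskian}
Let $X\to B$ have geometrically integral generic fiber of dimension $d$, and let $E_1,\dots,E_t$ be prime divisors on its fiber $X_0$. There is a constant $C$ with the following property. Let $P$ be an ample class over $X$, and let $H$ be a $\bQ$-Cartier divisor on $X$ with $H-P$ effective. Put $T=T(P|_{X_0})$ and $\tau_i=\sup\{\tau: \tau E_i\le P|_{X_0}\}$, using strict transforms.
\begin{enumerate}
\item There is an effective $\Theta\sim_\bQ H+CTA$ with $\ord_{E_i}\Theta\ge\frac{\tau_i}{d+2}-CT$ for all $i$.
\item If $X\to B$ is the normalization of a flat family on which $P=H$ is defined, then $\dfrac{\langle P^{d+1}\rangle}{(d+1)P^d\cdot X_0}\le P+CTA$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $s_1,\dots,s_R$ be a basis of the sections of $mP$ on the generic fiber, for $m\gg0$. Let $\alpha_1,\dots,\alpha_R$ be the leading exponents, in graded lexicographic order, of the $k(X)$-span of their Taylor series. Then $|\alpha_i|\le mT$, and $w=\det(\partial^{\alpha_i}s_j)\ne0$. Multiplying all $s_j$ by a function $h$ multiplies $w$ by $h^R$. So $w$ is a section of $RmH+\lceil RmT\rceil\Sigma$ wherever the $s_j$ are regular.

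A change of basis over $\overline{k(B)}$ changes $w$ by a scalar. In a basis adapted to $\ord_{E_i}$, the average order is at least $m\tau_i/(d+1)-o(m)$, by the concavity of $\vol^{1/d}$. Taking global sections for the $s_j$ gives (1). For (2), take local frames of the direct image of $\sO(mP)$, whose determinant is asymptotic to $m^{d+1}\langle P^{d+1}\rangle/(d+1)!$.
\end{proof}

\begin{cor}\label{cor:finite}
If $(X,L)$ is semistable and $\sigma(X)<1$, then $X$ has only finitely many small prime divisors.
\end{cor}

\begin{proof}
After an alteration, $X$ is smooth. Let $E_1,\dots,E_t$ be small prime divisors. As $\sS(L)$ is finite dimensional modulo $\equiv$, we have $E_i\le c\deg(E_i)L$ with $c$ fixed. Apply Lemma \ref{lem:wronskian}(1) to $rL+A$ over a point, and let $r\to\infty$. We get $\sum E_i/\deg E_i\le c(n+2)L$, which bounds $t$.
\end{proof}

\begin{prop}\label{prop:base}
Let $X\to B$ be a fibration whose fiber $(X_0,L)$ is rigid, of dimension $d>0$ and numerical dimension $\nu_0$. Flatten it, and put $M=\langle L^{\nu_0+1},A^{d-\nu_0}\rangle$. Then:
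\begin{enumerate}
\item $M$ is nef and $M\preceq L$;
\item over a moving subvariety $B'\subseteq B$, the numerical dimension of $L$ is $\nu_0+\nu(M|_{B'})$;
\item a Cartier divisor $N$ on a model of $B$ with $N\preceq L$ satisfies $N\preceq M$.
\end{enumerate}
\end{prop}

\begin{proof}
After a purely inseparable base change, Lemma \ref{lem:wronskian}(2) applies to $P=rL+A$. The class $\overline P=\langle P^{d+1}\rangle/(P^d\cdot X_0)$ equals $crM+O(1)$ with $c>0$. Dividing by $r$ gives (1).

In (2), the inequality $\ge$ follows from (1) and (F4). Put $b=\dim B'$. Over $B'$, the numbers $P^{d+i}\overline P^{\,b-i}$ form a log-concave sequence whose terms for $i=0,1$ agree. So $P^{d+b}\le(P^d\cdot X_0)\overline P^{\,b}$, which gives the inequality $\le$.

For (3), intersect $cL-N$ with $L^{\nu_0}A^{d-\nu_0}$ over a general curve, and use (F5).
\end{proof}

\section{Cotangent sheaves of bases of fibrations}\label{sec:bases}

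\begin{defn}
A \emph{degree function} on $X$ is a homomorphism $\gamma:\operatorname{Cl}(X)\to\bR$ that is non-negative on effective divisors. It extends to models, with value zero on exceptional divisors. We call $(X,\gamma)$ \emph{balanced} if $\gamma(K_X)=0$ and all tensor products of Frobenius pull-backs of $\Omega_X$ are $\gamma$-semistable.
\end{defn}

Let $f:X\dashrightarrow Y$ be dominant, with $X$ possibly defined over a larger field. Suppose that every prime divisor with $\gamma>0$ maps to a point of codimension at most one. Then $\gamma\circ f^*$ is a degree function on $Y$, again denoted by $\gamma$. Flattening achieves this condition.

For a coherent sheaf $\sG$ and a general curve $C$, let $\slp_C(\sG)$ be the infimum of the normalized slopes of quotient bundles of $\sG$ on finite covers of $C$. Lower bounds for $\slp_C$ add under tensor products. They pass to extensions, and to targets of generically surjective maps. A map defined only in codimension one extends to a model after a twist by an exceptional divisor. Such twists have degree zero, and we suppress them.

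Call a subvariety $V\subseteq X$ \emph{saturated} for $L$ if $\nu(L|_{V'})>\nu(L|_V)$ for every subvariety $V'\supsetneq V$.

\begin{lem}\label{lem:filtration}
Let $V$ be saturated, with ideal $I$, and let $\eta>0$. There are $b,c$ such that every $\sO_X/I^{[q]}$ has a finite filtration whose graded pieces are $\sO_V$-modules, each generically generated on $V$ after a twist by some $aA+a'L$ with $a\le\eta q+c$ and $a'\le bq$.
\end{lem}

\begin{proof}
We prove, for every coherent $\sF$ and every $\eta$, the same statement for all quotients of $\sF$ killed by $I^l$, with $l$ in place of $q$. It is preserved by extensions and by twists by powers of $\sO(A)$. By Noetherian induction we may take $\sF=\sO_{V'}$ for a subvariety $V'$. If $V'=V$ or $V'\not\supseteq V$, use the $I$-adic filtration.

Let $V'\supsetneq V$ have dimension $v$, and fix $t\ge2/\eta$. For a section of $m(rL+A)$ on $V'$, lying in $I^{tm}$ imposes $O(r^{\nu(L|_V)})m^v$ conditions. So for $r\gg0$ and $m\gg0$ there is such a section $s\ne0$. Filter by the powers $s^j$ with $j\le l/tm$, and apply induction to $\sO_{V'}/(s)$ with $\eta/2$.
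\end{proof}

\begin{lem}\label{lem:adjunction}
Let $V\not\subseteq\operatorname{Sing}X$ be saturated, with normalization $G$. Let $\gamma$ be a degree function on $G$ with $\gamma(L)=0$, which vanishes on prime divisors over $\operatorname{Sing}X$. Then $\gamma(K_G)\le\gamma(K_X)$.
\end{lem}

\begin{proof}
The sheaf $F^e_*\sO_X|_V=F^e_*(\sO_X/I^{[q]})$ has slope $\frac{q-1}{2q}\gamma(K_X)$ on $G$. Let $\mathfrak c$ be the conductor. Each graded piece in Lemma \ref{lem:filtration} contains a subsheaf of full rank that is a sum of copies of $\mathfrak c(-aA-a'L)$. Torsion only increases degrees. So the above slope is at least
\[
\tfrac{q-1}{2q}\gamma(K_G)-\eta\gamma(A)-O(1/q).
\]
Let $q\to\infty$, and then $\eta\to0$.
\end{proof}

\begin{lem}\label{lem:balanced}
\begin{enumerate}
\item Let $M$ be a nef divisor of maximal nef dimension on $X$, and let $\eta>0$. There are $b,c$ such that, for all $\sG$, $C$ and $e$,
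\[
\slp_C(F^e_*\sG)\ge\slp_C(\sG)/q-\big((\eta+c/q)A+bM\big)\cdot C.
\]
\item Let $\gamma(K_X)\le0$. Suppose that for each $\delta>0$ there are $e\ge1$, a Weil divisor $D$, and a $\bQ$-Cartier divisor $H$ on a model, with $\gamma(D)\le\delta q$, $\gamma(H)\le\delta$, and $\slp_C(F^e_*\sO(D))\ge-H\cdot C$ for all $C$. Then $(X,\gamma)$ is balanced.
\item If $M$ is as in (1), $\gamma(M)=0$ and $\gamma(K_X)\le0$, then $(X,\gamma)$ is balanced.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By (F4), the diagonal of $X\times X$ is saturated for $M_1+M_2$, where subscripts denote pull-backs from the factors. Apply Lemma \ref{lem:filtration} to $F^{e*}F^e_*\sG=p_{1*}(p_2^*\sG\otimes\sO/I^{[q]})$.

(2) Put $\sE=F^{e-1}_*\sO(D)$. The sheaf $F^*F_*\sE$ surjects onto the sheaf of first jets of $\sE$. So a line bundle quotient $\sQ$ of $\Omega_X$, on a cover of $C$, gives a quotient of $F^*F_*\sE$ that is an extension of $\sE$ by $\sQ\otimes\sE$. Taking degrees, we get $\slp_C(\Omega_X)\ge-H'\cdot C$, where
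\[
H'=2pH+2c_1(\sE)/\rk\sE,\qquad \gamma(H')\le4p\delta.
\]
By (F5), any quotient of a tensor product of Frobenius pull-backs of $\Omega_X$ has degree at least $-O(\delta)$, hence at least $0$. The whole tensor product has degree at most $0$.

(3) Combine (1) and (2), with $\sG=\sO_X$ and $D=0$.
\end{proof}

We recall the trace map in the form used in \cite{Pat14,Eji24}. Let $g:X\to Y$ be surjective, and let $\Delta_1$ be an effective $\mathbb Z_{(p)}$-divisor. Suppose that on the generic fiber the pair is $F$-pure and $\Lambda=K_X+\Delta_1$ is ample and $\mathbb Z_{(p)}$-Cartier. Put $\sE_m=g_*\sO(m\Lambda)$. For $m$ large and divisible, and $e$ large and divisible, multiplication and trace give a generically surjective map
\begin{equation}\label{eq:trace}
F^e_*(\sE_m^{\otimes a}\otimes\sE_{m'})\to\sE_m,\qquad (m-1)q+1=am+m',\quad m\le m'<2m.
\end{equation}
We produce $\Delta_1$ from a strongly $F$-regular boundary in two moves. First we add a general member of an ample $\bQ$-linear system \cite[Corollary 6.10]{SZ13}, obtaining $\Delta'$. Then we add $\Delta''/(p^j-1)$ with $j\gg0$, where $\Delta''\sim K_X+\Delta'+cA$ is effective. This arbitrarily small perturbation removes $p$ from the index.

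\begin{notation}\label{not:main}
Let $(X,\Delta)$ be a strongly $F$-regular pair of dimension $n$, and let $L$ be a nef $\bQ$-Cartier divisor with $L-(K_X+\Delta)$ nef. A \emph{base} of $(X,L)$ is a fibration $X\dashrightarrow Y$, with fiber $X_0$, together with a nef divisor $M$ of maximal nef dimension on $Y$ such that
\[
M\preceq L\quad\text{and}\quad\nu(L)=\nu(L|_{X_0})+\nu(M).
\]
The nef reduction $X\dashrightarrow Y_1$ has a proper generic fiber, on which $L\equiv0$, and it contracts all moving $L$-trivial curves \cite[Theorem 2.9]{CTX15}. By Proposition \ref{prop:base} it gives a base $(Y_1,M_1)$; if it is birational we take $M_1=L$. By (F1), $L\preceq M_1$.
\end{notation}

\begin{thm}\label{thm:balanced}
In Notation \ref{not:main}, let $f:X\dashrightarrow Y$ be a fibration, and let $M\preceq L$ be nef of maximal nef dimension on $Y$. Let $\gamma$ be a degree function on $X$ with $\gamma(L)=0$, which induces one on $Y$. Then $(Y,\gamma)$ is balanced.
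\end{thm}

\begin{proof}
The map $f$ factors through the nef reduction $g:X\dashrightarrow Y_1$. We choose $Y_1$ so that $g$ is equidimensional on a model of $X$.

\begin{step}
\emph{We change $\gamma$ on $X$, but not on $Y_1$, so that $(X,\gamma)$ is balanced.}

Any degree function vanishing on $L$ has $\gamma(K_X)\le0$. So by Lemma \ref{lem:balanced}(3) we may assume that $g$ is not birational. Take $A$ very ample. On $g^*\operatorname{Cl}(Y_1)_\bQ\oplus\bQ A\subseteq\operatorname{Cl}(X)_\bQ$, keep $\gamma$ on the first summand and give $A$ the value
\[
\sup\{\gamma(B): A-g^*B\text{ is $\bQ$-effective on }X\}.
\]
This functional is non-negative on effective classes. By M.~Riesz's extension theorem it extends to a degree function, which we now call $\gamma$. As $L\preceq M_1$, we still have $\gamma(L)=0$.

Given $\delta>0$, choose an effective $\Gamma\sim_\bQ A-g^*B$ with $\gamma(\Gamma)\le\delta$. Choose $\epsilon>0$ with $(X,\Delta+\epsilon\Gamma)$ strongly $F$-regular. We get $\Lambda=K_X+\Delta_1$ as above, arbitrarily close to $L+\epsilon(\Gamma+\delta A)$. Thus $\gamma(\Lambda)=O(\epsilon\delta)$, and $\Lambda-\epsilon A$ is ample on the generic fiber. Pass to the equidimensional model, with the strict transform of $\Delta_1$. This changes neither the generic fiber nor any degree.

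Apply Lemma \ref{lem:balanced}(1) on $Y_1$ to \eqref{eq:trace}, and let $e\to\infty$. With $H_\eta=\eta A_{Y_1}+bM_1$ we obtain
\[
\slp_C(\sE_m)\ge\tfrac{m-1}m\slp_C(\sE_m)-H_\eta\cdot C,\quad\text{so}\quad\slp_C(\sE_m)\ge-mH_\eta\cdot C.
\]
Now take $q\gg0$, and $m$ with $n\le m\epsilon/q\le2n$. Then $m\Lambda-nqA$ is effective on the generic fiber, and $H^0(X,nqA)$ spans $k(X)$ over $k(X)^q$. So $g^*F^e_*\sE_m\to F^e_*\sO(m\Lambda)$ is generically surjective. Hence
\[
\slp_C(F^e_*\sO(m\Lambda))\ge-\big((2n/\epsilon+1)H_\eta+(c/q)A_{Y_1}\big)\cdot C.
\]
The divisor on the right has degree at most $\delta$ if $\eta$ is small and $q$ is large. Also $\gamma(m\Lambda)=O(\delta q)$. So Lemma \ref{lem:balanced}(2) applies.
\end{step}

\begin{step}
\emph{We construct a foliation of degree zero along $f$.}

From now on we only use that $(X,\gamma)$ is balanced. We may assume that $f$ is an equidimensional morphism, of relative dimension $d$. Put $R=k(X)$ and $K=k(Y)$. Take a finite purely inseparable $B\to Y$ such that the reduced pull-back $\sV\subseteq B\times X$ is separable over $B$.

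By (F4), $\sV$ is saturated for $M+L$: a larger subvariety has positive dimensional fibers over $X$, and $M$ is non-trivial on them. Lemma \ref{lem:adjunction} gives $\gamma(K_{\sV/B})\le0$ on the normalization. So $\sT_{\sV/B}$ has non-negative degree. For $a\gg0$ its pull-back is a rank $d$ subsheaf of $F^{a*}\sT_{X/Y}$, of degree zero by semistability.

Let $\sG_a$ be the largest degree zero subsheaf of $F^{a*}\sT_{X/Y}$. Every map from a semistable sheaf of degree zero to $F^{a*}\sT_{X/Y}/\sG_a$ vanishes. Apply this to the second fundamental form of the canonical connection, which is defined on $\sG_a\otimes\sT_X$. Cartier descent gives $\sG_a=F^{a*}\sG$, where $\sG=\sG_0$. Applying it to the bracket and to the $p$-th power shows that $\sG$ is a $p$-closed foliation.

Let $\pi:X\to X_1=X/\sG$ be the quotient, which maps to $Y$. In codimension one there is an exact sequence \cite{Eke87}
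\[
0\to\sG\to\sT_X\to\pi^*\sT_{X_1}\to F^*\sG\to0.
\]
So $X_1$ is balanced, and we can iterate. We obtain fields $R=R_0\supseteq R_1\supseteq\dots\supseteq K$.
\end{step}

\begin{step}
\emph{Some $X_i\to Y$ is separable.}

Let $K'$ be the perfect closure of $K$. As the pull-back of $\sG$ contains $\sT_{\sV/B}$, we have $R_{i+1}K'=(R_iK')^p$, which has index $p^d$ in $R_iK'$. Hence the length of $R_i\otimes_KK'$ is $[R_i:R_{i+1}]/p^d$ times that of $R_{i+1}\otimes_KK'$. These lengths cannot decrease forever. After renumbering, $[R_i:R_{i+1}]=p^d$ for all $i$.

Then $R$ and $R_iK'$ are linearly disjoint over $R_i$. So the $R$-linear relations among elements of $K'$ are defined over $\bigcap R_i$. This field lies in $\bigcap(RK')^{p^i}$, so it is algebraic over $K$, and equals $K$. Thus $R/K$ is separable.

Now $f^*\Omega_Y\subseteq\Omega_X$ gives $\gamma(K_Y)\le0$, and Lemma \ref{lem:balanced}(3) concludes the proof.\qedhere
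\end{step}
\end{proof}

\begin{defn}
Let $G$ have dimension $d$, and let $L$ be nef on $G$. We call $(G,L)$ \emph{elementary} if it is stable, $0<\nu<d$, and $G$ is balanced for a degree function $\gamma$ with $\gamma(L)=0$ and
\begin{equation}\label{eq:dominant}
H\cdot L^\nu A^{d-\nu-1}\le\gamma(H)\quad\text{for all nef classes $H$ over $G$}.
\end{equation}
\end{defn}

\begin{cor}\label{cor:elementary}
Let $(Y,M)$ be a base with $M$ not big. Let $\sV\to B$ be a covering family of subvarieties of minimal slope, and of minimal dimension among these, with $\sV\to Y$ generically finite. Replace $Y$ by a model that flattens $X\dashrightarrow Y$ and makes $\sV\to Y$ finite. Then the fiber $(G,M)$ of $\sV\to B$ is elementary.
\end{cor}

\begin{proof}
The pair $(G,M)$ is stable, with slope in $(0,1)$, and its image in $Y$ is saturated. Lemma \ref{lem:rigid} and Proposition \ref{prop:base} give a nef class $M_B\preceq M$ on $B$, after we replace $B$ by a model. It has maximal nef dimension, by saturation.

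Let $\widetilde\sV$ be the normalization of the dominant component of the preimage of $\sV$ in $B\times X$. Let $\widetilde G$ be its fiber over $B$, and put $\tilde\nu=\nu(L|_{\widetilde G})$. By (F4),
\[
\nu(L)\ge\tilde\nu+\nu(M_B)\ge\nu(L|_{X_0})+\nu(M|_G)+\nu(M_B)=\nu(L),
\]
so equality holds throughout. Let $\gamma$ be the degree function $L^{\tilde\nu}A^{\dim\widetilde G-\tilde\nu-1}$ on $\widetilde G$. It vanishes on $L$ and $M$. Since $\tilde\nu=\nu(L|_{X_0})+\nu(M|_G)$ and $M\preceq L$, a multiple of $\gamma$ satisfies \eqref{eq:dominant} for $(G,M)$.

We claim that $\gamma$ induces a degree function on $X$. Let $E\subseteq\widetilde\sV$ be a horizontal prime divisor with $\gamma(E)>0$. Then $\nu((L+M_B)|_E)\ge\nu(L)$ by (F4). Lemma \ref{lem:hodge}, applied on a smooth alteration, gives $\nu(L|_E)=\nu(L)$. If $E\to X$ had positive dimensional fibers, then $M_B$ would be non-trivial on them. This would give $\nu(L+M_B)>\nu(L)$, contrary to $M_B\preceq L$. The claim follows.

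So $\gamma$ also induces degree functions on $Y$ and on $G$. By Theorem \ref{thm:balanced} and Lemma \ref{lem:adjunction}, $\gamma(K_G)\le\gamma(K_Y)=0$. Apply Lemma \ref{lem:balanced}(3).
\end{proof}

\section{Varieties with many correspondences}\label{sec:sym}

In this section $(G,L)$ is stable of dimension $d$, with $0<\nu<d$, and $\deg N=N\cdot A^{d-1}$. A \emph{symmetry} is a $d$-dimensional subvariety $W\subseteq G\times G$ that dominates both factors and satisfies $\nu((L_1+L_2)|_W)=\nu$. By (F1), this means that $L_1\preceq L_2\preceq L_1$ on $W$. So dominant components of compositions of symmetries are symmetries.

\begin{prop}\label{prop:symmetry}
There are a finite set of prime divisors on $G$ and a constant $C$ with the following property. Let $P'$ be an ample class over $G$. Suppose that $G\times G$ is covered by a family of symmetries on whose generic member $P'_1\le bP'_2$ and $P'_2\le bP'_1$. Then there is an effective divisor $E$, supported on the finite set, whose strict transform satisfies $E\le b^2P'$, and
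\[
\deg E\ge\deg P'/C-Cb^2\,P'\cdot L^\nu A^{d-\nu-1}.
\]
\end{prop}

\begin{proof}
We work with generic points in a large algebraically closed field. Write $x\approx_ay$ if the locus of $(x,y)$ over $\overline{k(a)}$ is a symmetry. Its \emph{parameter} is its Chow point.

\begin{step}\label{step:param}
\emph{If $x\approx_ay$, then the parameter is algebraic over $k(x,y)$. In particular it has dimension at most $d$.}

Let $\mathcal W\to B$ be the family over the locus of the parameter. Its fiber is semistable, hence rigid. Proposition \ref{prop:base} gives $M_B\preceq L_1+L_2$. The members over a moving curve of $B$ sweep out a $(d+1)$-fold, whose numerical dimension exceeds $\nu$ by (F4). So $M_B$ has maximal nef dimension. Therefore $\mathcal W\to G\times G$ is generically finite onto its image.
\end{step}

\begin{step}
\emph{We construct a commutative algebraic group.}

We use Hrushovski's group configuration theorem \cite[Chapter 5, Theorem 4.5]{Pil96} in the following form. Let $a,a',a'',x,y,z$ each have dimension $d$, and let their total dimension be $3d$. Suppose that in each of the triples
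\[
(a,a',a''),\quad(a,x,y),\quad(a',y,z),\quad(a'',x,z)
\]
every member is algebraic over the other two. Then, after an independent extension of $k$, there are a connected $d$-dimensional algebraic group $\bG$ and points $\bar a,\bar x,\bar y\in\bG$, interalgebraic with $a,x,y$ respectively, such that $\bar y=\bar a\bar x$.

Fix one covering family of symmetries; if there is none, there is nothing to prove. Take $x,y,z$ independent. Let $a,a'$ be parameters of members through $(x,y)$ and $(y,z)$, and let $a''$ be the parameter of the composite through $(x,z)$. The hypotheses hold by Step \ref{step:param}, since each of the three symmetries is a component of a composite of the other two.

Let $G_1$ be a normal projective variety with function field $k(y,\bar y)$. We choose it with a morphism to $G$, and write $\psi:G_1\dashrightarrow\bG$ for the second projection. For independent generic $y_1,y_2\in G_1$ we have
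\[
y_1\approx y_2\quad\text{over }\psi(y_2)\psi(y_1)^{-1},\quad\text{and also over }\psi(y_1)^{-1}\psi(y_2).
\]
For the first statement, take two independent copies of $(a,y)$ over $\overline{k(x)}$. For the second, note that $M_B\preceq L_2$ over $\overline{k(x)}$, and that $\nu(M_B)=\nu$ by Proposition \ref{prop:base}(2). So $L_2\preceq M_B$ there as well. Now take two independent copies of $(x,y)$ over $\overline{k(a)}$.

Composing the two, we see that the generic map $t\mapsto gth$ is the image of a symmetry. By Step \ref{step:param} these maps form a family of dimension at most $d$. So the center of $\bG$ has dimension $d$, and $\bG$ is commutative.
\end{step}

\begin{step}\label{step:translate}
\emph{For independent generic $y,y^*\in G_1$, we have $P'_2\le b^2P'_1$ on the locus of $(y,y^*)$ over $\overline{k(h)}$, where $h=\psi(y^*)-\psi(y)$.}

Take $x,y,z$ independent, with $y,z\in G_1$. Let $a$ be the parameter of a member of the \emph{given} family through $(x,y)$, and put $g=\psi(z)-\psi(y)$. Then $x\approx_{a,g}z$. The parameter $c$ of this symmetry is algebraic over $k(x,z)$, and $a$ is algebraic over $k(c,g)$.

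Take an independent copy $(y^*,g^*)$ of $(y,g)$ over $\overline{k(x,z)}$. Then $x,c,g,g^*$ are independent. Over $\overline{k(c,g,g^*)}$, both $(x,y)$ and $(x,y^*)$ are generic points of members of the given family. The inequality follows.
\end{step}

\begin{step}
\emph{We conclude.}

Let $\bG_0\subseteq\bG$ be the largest connected affine subgroup. We may assume that $G_1\to\bG/\bG_0$ is a morphism. Let $G_1^\circ\subseteq G_1$ be an open set on which $\psi$ is finite onto its image. Take a general $\Gamma\sim_\bQ P'$, and put $\overline\Gamma=\psi_*\Gamma/\deg\psi$.

Work on a model of $G_1$ that carries $P'$. For generic $h$, let $\Gamma_h$ be the closure of the pull-back to $G_1^\circ$ of the translate of $\overline\Gamma$ by $h$. Averaging Step \ref{step:translate} over the choices of $y^*$ gives $\Gamma_h\le b^2P'$. The correspondence involved is independent of $P'$, so $\deg\Gamma_h\ge\deg P'/C$.

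A multiple of $\overline\Gamma$ is defined by a section $s$ of a $\bG_0$-linearized line bundle. The span of the $\bG_0$-translates of $s$ contains an eigenvector $s_0$. Its divisor is pulled back from the abelian variety $\bG/\bG_0$.

Consider a prime divisor that is exceptional or lies outside $G_1^\circ$. The order along it, taken after translation by $h$, is a translation invariant valuation $v$ on $k(\bG)$. So $t\mapsto v(t^*s/s)$ is a homomorphism $\bG_0(k)\to\mathbb Z$, and hence zero. It follows that $v(s_0/s)\ge0$. Therefore
\[
\Gamma_h\sim_\bQ E_1+\Theta,
\]
where $\Theta$ is nef on $\bG/\bG_0$, and $E_1$ is effective and supported on such prime divisors.

The rational linear form $\Theta\mapsto\Theta\cdot L^\nu A^{d-\nu-1}$ is positive on non-zero nef classes of $\bG/\bG_0$. Indeed, it is the trace pairing with a semi-positive rational endomorphism. If that had a kernel, the form would vanish on a non-zero rational nef class, which is numerically semi-ample. This would give a moving divisor of $G$ of numerical dimension less than $\nu$, contradicting stability. Hence $\deg\Theta\le Cb^2P'\cdot L^\nu A^{d-\nu-1}$. Let $E$ be the normalized push-forward of $E_1$ to $G$.\qedhere
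\end{step}
\end{proof}

\section{The main technical theorem}\label{sec:technical}

Let $U\subseteq k(Z)$ be finite dimensional, and let $R(U)$ be the dimension of its $k(Z)^q$-span. On a model of $Z$, the image of $U\otimes\sO\to F^e_*k(Z)$ defines a quotient bundle $\sQ$ of $U\otimes\sO$, of rank $R(U)$. We call the nef class $\Pi(U)=\det\sQ$ the \emph{Pl\"ucker class}.

The next lemma replaces the differentiation argument of \cite{EKL95,HK03}. We write $\varepsilon(Q)$ for the Seshadri constant at a very general point.

\begin{lem}\label{lem:gap}
Given $n$ and $b$, there is a constant $C$ with the following property. Let $Q$ be ample on an $n$-fold $Z$, and put $\mu^n=Q^n$. For $q\gg0$ choose a divisible $m$ with $m\mu/q\in[2n,3n]$, and put $U=H^0((n+2)mQ)$. Suppose that
\[
\Pi(U)\le bR(U)Q/\mu\quad\text{and}\quad\varepsilon(Q)<\mu/C.
\]
Then there is a moving subvariety $W$ of dimension $0<w<n$ with $Q^w\cdot W\le C\mu^w$.
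\end{lem}

\begin{proof}
Put $R=R(U)$ and $U'=H^0((n+1)mQ)$. The Koszul complex of $n+1$ sections of $mQ$ without common zeros shows that $R\le(n+1)R(U')$. Fix a very general point $x$, and let $U_x=\ker(U\to\sQ_x)$. Some $s\in H^0(mQ)$ has multiplicity at least $nq$ at $x$, and then $sU'\subseteq U_x$. So $U_x\otimes\sO\to\sQ$ vanishes at $x$ and has generic rank at least $R/(n+1)$.

Let $B_j$ be the locus where this rank is less than $j$. Wedge the $j\times j$ minors with the global sections of $\bigwedge^{R-j}\sQ$. This gives sections of $\Pi(U)$ that cut out $B_j$ and have multiplicity at least $j-i$ along $B_i$.

Put $t=\lfloor R/(n+1)^2\rfloor$; note that $R\to\infty$ with $q$. A curve $\Gamma\ni x$ that is not contained in $B_t$ satisfies $t\mult_x\Gamma\le bR\,Q\cdot\Gamma/\mu$. So, if $C$ is large, $B_t$ contains a curve through $x$. Choose nested components of $B_t\subseteq B_{2t}\subseteq\dots\subseteq B_{nt}$ containing that curve. None is the whole variety, so two consecutive ones coincide. Call this component $W$. By (F3), $t^{n-w}Q^w\cdot W\le(bR/\mu)^{n-w}\mu^n$.
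\end{proof}

\begin{lem}\label{lem:uniform}
Let $L$ be nef and $A$ nef and big on an $n$-fold, with $0<\nu<n$. Let $M$ be a $\bQ$-Weil divisor with $L\le M\preceq L$. There is $\eta_0>0$ such that the following holds for $r\gg0$. If $H$ is a nef class over the variety with
\[
H\le r(M+\eta_0A)\quad\text{and}\quad H\cdot L^\nu A^{n-\nu-1}\le L^\nu A^{n-\nu},
\]
then $H\le C(rM+A)$, where $C$ depends only on $n$.
\end{lem}

\begin{proof}
Let $v(\eta)$ be the supremum of $J^\nu A^{n-\nu}$ over nef classes $J\le M+\eta A$. Put $v=\lim_{\eta\to0}v(\eta)>0$, and choose $\eta_0$ with $v(\eta_0)\le2v$. Averaging with $L$ gives nef classes $L/2\le J_\eta\le M+\eta A$ with $J_\eta^\nu A^{n-\nu}\ge2^{-\nu-1}v$. So $(rJ_\eta+A)^n\ge2^{-\nu-1}vr^\nu$.

Consider the numbers $r^iH\cdot J_\eta^iA^{n-1-i}$ as $\eta\to0$.
\begin{itemize}
\item For $i>\nu$ they tend to $0$.
\item For $i=\nu$ the limit superior is at most $vr^\nu$, by Lemma \ref{lem:hodge}.
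\item For $i=\nu-1$ they are at most $2^{\nu+1}vr^\nu$, since $(H/r+J_\eta)/2\le M+\eta_0A$.
\item For $i<\nu-1$ they are $O(r^{\nu-1})$.
\end{itemize}
Now apply (F1) to $H$ and $rJ_\eta+A$.
\end{proof}

\begin{thm}\label{thm:technical}
Let $(G,L)$ be elementary. There is a constant $C$ with the following property. Let $G'$ be a model of $G$, and let $N'$ be a pseudo-effective real combination of small Weil divisors on $G'$. Then there is an effective $\bR$-divisor $E$ on $G$, whose strict transform satisfies $E\le N'$, with $\deg E\ge\deg N'/C$.
\end{thm}

\begin{proof}
Throughout, $A$ is pulled back from $G$, and $\sigma=\nu/d$. The letter $C$ denotes constants depending only on $(G,L,A,\gamma)$.

\begin{step}
\underline{Setup.} The prime divisors of $G$ along which $N'$ has positive asymptotic multiplicity are small. By Corollary \ref{cor:finite} they are finite in number. Subtracting them with these multiplicities, we may assume that there are none. Then for each $\eta>0$ there are nef classes $H\le N'+\eta A$ with $\deg H\ge\deg N'$.

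For $t\in\mathbb N$, round the coefficients in $tN'$ to obtain an integral divisor $N_t$. For a suitable $c$ independent of $t$, the divisor $M=N_t+cL$ satisfies
\[
L\le M,\qquad\pm N_t\le M,\qquad tN'\le M\le tN'+2cL.
\]
It suffices to find an effective $E_t\le M$ on $G$ with $\deg E_t\ge t\deg N'/C-O(1)$. Indeed, $E_t$ is supported on the finitely many small prime divisors, so we can take a limit of $E_t/t$.

Fix $t$. For $r\gg0$ put $P=rM+A$ and $\lambda^d=\vol(P)$. Then $\lambda=O(r^\sigma)$, with a constant depending on $M$. By (F2) we may choose an ample class $P'$ over $G'$ such that $P-P'$ is effective on $G'$, $P'^d\ge\lambda^d/C$, and $P'-\frac13(rL+A)$ is nef. Every nef class $H\le P$ satisfies $H\le CP'$. In particular $\deg P'\ge rt\deg N'/C$.

By stability, a moving $W\subsetneq G$ of dimension $w>0$ has $\nu(L|_W)\ge\sigma w+1/d$. By integrality,
\begin{equation}\label{eq:large}
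P'^w\cdot W/\lambda^w\to\infty\quad\text{as $r\to\infty$, uniformly in }W.
\end{equation}
\end{step}

\begin{step}
\underline{Goal:} we bound determinants of subsheaves of Frobenius push-forwards.

On the smooth locus, $F^{e*}F^e_*\sO(D)$ is filtered by the powers of the ideal of the diagonal. The graded pieces are truncated symmetric powers of $\Omega_{G'}$, twisted by $D$. By duality they embed in $\sT_{G'}^{\otimes l}((q-1)K_{G'}+D)$, with $l\le d(q-1)$. Since $G$ is balanced, every subsheaf satisfies $c_1/\rk\le D+q\Xi$, where $\gamma(\Xi)\le0$ and $\Xi\le c'A$ for a fixed $c'=c'(G')$. We call such $\Xi$ \emph{admissible}. Subsheaves of $F^e_*\sO(D)$ then satisfy $c_1/\rk\le D/q+\Xi$.

By \eqref{eq:dominant} and Lemma \ref{lem:uniform}, the following holds for nef classes $H$, admissible $\Xi$, $0\le\tau=O(\lambda)$, and $r\gg0$:
\begin{equation}\label{eq:star}
H\le P+\tau\Xi\quad\Longrightarrow\quad H\le CP'.
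\end{equation}
Here $C$ does not depend on $\tau/\lambda$. The same holds on $G'\times G'$ for $P_{12}=P_1+P_2$ and $P'_{12}=P'_1+P'_2$. There we use the sum of the $\gamma$-degrees on the two general slices.

In particular $P'$ satisfies the first hypothesis of Lemma \ref{lem:gap}. By \eqref{eq:large}, we obtain
\begin{equation}\label{eq:seshadri}
\varepsilon(P')\ge\lambda/C,\quad\text{and hence}\quad T(P')\le C\lambda.
\end{equation}
\end{step}

\begin{step}\label{step:det}
\underline{Setup.} Let $\ell\ge\lambda$ be rational with $\ell=O(\lambda)$. Let $N$ be an integral Weil divisor with $P\pm\ell N$ big, and put $N_{12}=N_1-N_2$. Choose effective divisors $\Gamma_\pm$ and rational functions $s_\pm$ with $b\Gamma_\pm=b(P\pm\ell N)+\dv s_\pm$, for a divisible integer $b$. In the field $k(G\times G)(z)$ put
\[
u=(s_+/s_-)\otimes(s_-/s_+)\,z^{2b\ell}.
\]
Let $G''$ be the model carrying $P'$. Let $Z$ be the normalization of $G''\times G''\times\mathbb P^1_u$ in this field. Put $\xi=\frac1b\sO_{\mathbb P^1}(1)$ and $Q=P'_{12}+\xi$. Then $Q$ is ample, and $\mu^{2d+1}:=Q^{2d+1}$ equals $\ell\lambda^{2d}$ up to a factor $C$. By integral closedness, $H^0(Z,mQ)$ is identified with a graded subspace of
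\[
\mathbf R_m=\bigoplus_{|j|\le m\ell}H^0(2mP+jN)\otimes H^0(2mP-jN)\,z^j.
\]
Note that $\dim\mathbf R_m\le C(m\mu)^{2d+1}$ for $m\gg0$.

\underline{Goal:} we show that $\varepsilon(Q)\le C\lambda$.

Suppose that $\varepsilon(Q)>(2d+2)\tau$. Take $q\gg0$ and a divisible $m$ asymptotic to $q/\tau$. Then $\mathbf R_m$ separates $(2d+1)q$-jets at a general point, so it spans $k(Z)$ over $k(Z)^q$. Put $\sF=F^e_*\sO(2mP)$. Considering the weights divisible by $q$, we see that
\[
\bigoplus_{|i|\le m\ell/q}H^0(\sF(iN))\otimes H^0(\sF(-iN))\otimes\sO(-iN_{12})\longrightarrow\sF\boxtimes\sF
\]
is generically surjective.

Take a non-zero maximal minor, and restrict it to $G'\times\{y\}$ for a very general $y$. Its class is at most $q^{2d}(3mP/q+\Xi)$ with $\Xi$ admissible. Apply \eqref{eq:star} and \eqref{eq:seshadri} to the mobile part of its complete linear system. The multiplicity of the minor at $y$ is at most $Cq^{2d}\lambda/\tau$. So the map has rank at least $q^{2d}(1-C\lambda/\tau)$ at $(y,y)$.

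On the diagonal $N_{12}$ is trivial, and the target is $\sF\otimes\sF=F^e_*\sE$, where $\sE=(F^{e*}\sF)(2mP)$ has rank $q^d$. Therefore $H^0(\sE)$ generates a subsheaf of $F^e_*\sE$ of rank at least $q^{2d}(1-C\lambda/\tau)$.

We bound this rank from above. Let $\sE'\subseteq\sE$ be generated by all global sections. Let $\sE''\subseteq\sE'$ be generated by those vanishing to order at least $q/4$ at a very general point. Then $\det\sE'$ has a section of multiplicity at least $\frac q4\rk\sE''$ there. By \eqref{eq:star} and \eqref{eq:seshadri}, $\rk\sE''\le Cq^d\lambda/\tau$. The sections used for $\sE''$ have codimension at most $q^{2d}/8$ in $H^0(\sE)$, because $d\ge2$. Hence
\[
1-C\lambda/\tau\le1/8+C\lambda/\tau,
\]
which gives $\tau\le C\lambda$.
\end{step}

\begin{step}
\underline{Goal:} $Q$ satisfies the first hypothesis of Lemma \ref{lem:gap}, with a constant independent of $\ell/\lambda$.

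Let $U=\bigoplus U_jz^j\subseteq\mathbf R_{m'}$ be as in that lemma, so $m'/q\le C/\mu$, and put $R=R(U)$. For $0\le j<q$, let $\sQ_j\subseteq F^e_*\sO(2m'P_{12}+jN_{12})$ be the image of $\bigoplus_iU_{j+qi}\otimes\sO(-iN_{12})$. Put $D=\sum c_1(\sQ_j)$. Since $\pm N\le P/\ell$ and $\mu\le C\ell$, we have $D/R\le CP_{12}/\mu+\Xi$.

The Pl\"ucker coordinates have the form $wz^i$, with $w\in H^0(D+iN_{12})$ and $|i|\le I:=CR\ell/\mu$. The sections $w$ have no common prime divisor. Choose effective $\Gamma'_\pm\sim_\bQ P_{12}\pm\ell N_{12}$. The divisors
\[
\{w=0\}+\tfrac{I-i}{2\ell}\Gamma'_++\tfrac{I+i}{2\ell}\Gamma'_-\ \sim_\bQ\ D+\tfrac I\ell P_{12}
\]
span a $\bQ$-linear system whose fixed part is contained in $\frac I\ell(\Gamma'_++\Gamma'_-)$. Applying \eqref{eq:star} to its mobile part gives $D\le CRP_{12}/\mu$.

So, for divisible $a$, the $a$-th power of the Pl\"ucker system embeds in some $\mathbf R_m$ with $m\le CaR/\mu$. The bound on $\dim\mathbf R_m$ gives $\Pi(U)\le CRQ/\mu$, as in (F2).
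\end{step}

\begin{step}\label{step:alt}
\underline{Goal:} if $\ell/\lambda$ is close to a suitable large constant and $r\gg0$, then one of the following holds.
\begin{itemize}
\item[(a)] $G\times G$ is covered by symmetries on which $P'_1\le CP'_2$ and $P'_2\le CP'_1$.
\item[(b)] There are an integer $0<a\le C$ and a divisor $D\sim aN$ with $|D|\le CP/\lambda$.
\end{itemize}
Here $|D|$ is obtained by taking absolute values of the coefficients.

For $\ell/\lambda$ large, Step \ref{step:det} and Lemma \ref{lem:gap} give a moving $W\subseteq Z$, of dimension $0<w\le2d$, with
\[
Q^w\cdot W\le C(\ell/\lambda)^{w/(2d+1)}\lambda^w.
\]
If $W$ were a union of fibers over $G\times G$, then \eqref{eq:seshadri} would give $Q^w\cdot W\ge\ell\lambda^{w-1}/C$. This is impossible for $\ell/\lambda$ large. We now fix the size of $\ell/\lambda$ and absorb it in $C$.

So $W$ is generically finite, of degree at most $C$, over its image $\overline W\subseteq G\times G$. Moreover $P_{12}'^w\cdot\overline W\le C\lambda^w$, so $\sigma(\overline W)\le\sigma$. By stability and (F4), the image and the fiber of each projection of $\overline W$ have dimension $0$ or $d$. Hence $\overline W$ is a symmetry, a slice, or all of $G\times G$. In the first case (F1) gives (a).

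In the other cases we restrict to a general slice, say $G\times\{y\}$. We obtain $W_1\to G$ of degree $a\le C$, with $\xi\cdot P'^{d-1}\cdot W_1\le C\lambda^d$. So $\xi\le CP'$ on $W_1$. Put $D=aN-\dv\Nm(z)$. Then
\[
2b\ell D=ab(\Gamma_+-\Gamma_-)-\dv\Nm(u).
\]
The zeros and the poles of $\Nm(u)$ are bounded by the push-forward of $b\xi$. This gives (b).
\end{step}

\begin{step}
\underline{Goal:} we construct $E_t$.

Suppose that (a) holds for infinitely many $r$. Apply Proposition \ref{prop:symmetry}, divide by $Cr$, and take a limit. As $P'\cdot L^\nu A^{d-\nu-1}$ is bounded, this gives $E_t$.

Otherwise (b) holds for all $r\gg0$ and all $N=2^iN_t$ with $2^i\ell\le r$. So there are $D_i\sim a_i2^iN_t$ with $|D_i|\le CP/\lambda$. A principal divisor $D$ with $|D|\le CP/\lambda$ is zero, since otherwise the members of its pencil would violate \eqref{eq:large}. Applying this to $a_iD_{i+1}-2a_{i+1}D_i$ gives $D_i/a_i=2^iD_0/a_0$. Taking $i$ maximal, we obtain
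\[
|D_0/a_0|\le CP/r=C(M+A/r).
\]
The same uniqueness shows that $D_0/a_0$ does not depend on $r$. So $|D_0/a_0|\le CM$, while $\deg|D_0/a_0|\ge\deg N_t$. Let $E_t$ be the push-forward of $|D_0/a_0|/C$ to $G$.\qedhere
\end{step}
\end{proof}

\section{Descent of pseudo-effective classes}\label{sec:descent}

\begin{prop}\label{prop:subtract}
Let $\sV\to\sY$ be finite and surjective, and let $\sV\to B$ be a morphism whose fiber $(G,M)$ is elementary. Let $N$ be a pseudo-effective $\bR$-Cartier divisor on $\sY$ with $N|_G\in\sS(M)$. Then there is an effective $\bR$-divisor $D\le N$ with $\deg(N-D)|_G=0$.
\end{prop}

\begin{proof}
Call a prime divisor of $\sY$ \emph{horizontal} if its pull-back to $G$ is non-zero. By Corollary \ref{cor:finite}, only finitely many of these occur in effective divisors $D\le N$. Choose a maximal such $D$ with horizontal support, and suppose that $\delta=\deg(N-D)|_G>0$.

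After a finite base change, $\sV\to B$ is separable. Take a generically \'etale alteration $\sY_1\to\sV$ with $\sY_1$ smooth \cite{dJ96}, and replace $B$ by the Stein factorization. Let $D_1$ be the part of the pull-back of $D$ that is not exceptional over $\sY$. Choose effective $\Gamma_i\sim_\bR N+A/i$ containing $D$. For $m\ge1$, form the sum of test ideals
\[
\mathfrak b_m=\sum_{i\ge m}\tau\big(\sY_1,m(\Gamma_i-D_1)\big).
\]
By the global generation theorem for test ideals \cite[Theorem 4.1]{Mus13}, there are Cartier divisors $H_m$ with the following properties. The classes $H_m-m(N-D_1)$ are ample and bounded, and $\mathfrak b_m(H_m)$ is globally generated. Let $B_m$ be the divisor of $\mathfrak b_m$ on its normalized blow-up. After adding a fixed ample divisor to $H_m$, the class $P_m=H_m-B_m$ is ample.

On a smooth variety, $v(\tau(\Gamma))\le v(\Gamma)$ for every divisorial valuation $v$. So the pull-back of $\Gamma_i$ contains $D_1+B_m/m$ for all $i\ge m$. Restrict to $G$ the valuations of the components of $D_1+B_m$ on the fiber. Let $G'$ be a model extracting these valuations $v$, and put
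\[
N'=N-\sum_v\big(\liminf_iv(\Gamma_i)\big)\,v.
\]
Then $N'$ is pseudo-effective, and it is a combination of small divisors. By the maximality of $D$, its push-forward to $G$ is $(N-D)|_G$.

Theorem \ref{thm:technical} gives an effective $E\le N'$ with $\deg E\ge\delta/C$. By Corollary \ref{cor:finite}, for infinitely many $m$ it contains $cE_0$, for a fixed prime divisor $E_0$ and a fixed $c>0$. Let $E_1$ be a prime divisor over $E_0$ on the fiber of $\sY_1$. Pulling back, we get $cmE_1\le P_m$ on the fiber.

On the fiber we also have $P_m\le O(m)M+O(1)A$, so $T(P_m)=o(m)$ by Lemma \ref{lem:rigid}. Lemma \ref{lem:wronskian}(1) gives an effective divisor of class $m(N-D_1)+o(m)$ on $\sY_1$, with order at least $cm/(d+2)-o(m)$ along $E_1$. Divide by $m$, take the limit, and push forward to $\sY$. This shows that $D$ can be increased, a contradiction.
\end{proof}

In characteristic zero, statements like the next one are proved in \cite{Leh15}.

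\begin{lem}\label{lem:trivial}
Let $g:\sY\to B$ have one-dimensional fiber. Let $N$ be a pseudo-effective $\bR$-Cartier divisor of degree zero on the fiber. After alterations of $\sY$ and $B$, we have $N\equiv D+g^*N_B$ with $D$ effective and $N_B$ pseudo-effective.
\end{lem}

\begin{proof}
By \cite[3.6 and 5.8]{dJ96} we may assume that $g$ is a split semistable curve, with $\sY$ and $B$ smooth. Subtract a maximal effective divisor supported over the discriminant, keeping $N$ pseudo-effective. Then $N$ is pseudo-effective on each prime divisor over the discriminant. So it has non-negative degree, and hence degree zero, on every fiber component over a point of codimension one.

The class $N_B=g_*(N\cdot A)/\deg(A|_{\mathrm{fiber}})$ is pseudo-effective. Let $C\subseteq\sY$ be a very general complete intersection curve. On the surface $\sY\times_BC$, the class $N$ is pseudo-effective and trivial on all fiber components. By Zariski decomposition on a resolution, it is numerically a multiple of the fiber. So $(N-g^*N_B)\cdot C=0$. As the curves $C$ span $N_1(\sY)$, we get $N\equiv g^*N_B$.
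\end{proof}

Let $k_0\subseteq k$ be an uncountable algebraically closed subfield over which $k$ has finite transcendence degree; we allow $k_0=k$. A \emph{spreading} of a $k$-variety $Y$ is a morphism $\sY\to S$ of $k_0$-varieties with $\overline{k_0(S)}=k$, whose fiber is a model of $Y$.

\begin{thm}\label{thm:structure}
In Notation \ref{not:main}, there is a fibration $X\dashrightarrow Z$ such that ample divisors on $Z$ are small, with the following property. Let $N$ be a pseudo-effective $\bR$-Cartier divisor on a spreading of $X$, with $N|_X\in\sS(L)$. Then on some alteration $N\equiv D+N_Z$, where $D$ is effective and $N_Z$ is a pseudo-effective class on a spreading of $Z$.
\end{thm}

\begin{proof}
Let $(Y,M)$ be a base with $\dim Y>0$ and $M$ not big. We construct a base $(Y',M')$ of smaller dimension, to which pseudo-effective classes descend. Let $\sV\to B$ be as in Corollary \ref{cor:elementary}, with slope $\sigma$.

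\begin{step}
\emph{We construct $Y'$.}

An algebraically closed field $k\subseteq K\subseteq\overline{k(Y)}$ defines a fibration on an alteration of $Y$. Let $K_1,\dots,K_t$ be the conjugates of $\overline{k(B)}$. Their intersection $K_\infty$ is Galois invariant, so it comes from a fibration $Y\dashrightarrow Y'$.

We claim that its fiber has slope $\sigma$. Choose a minimal $K\supseteq K_\infty$ whose fiber has slope $\sigma$. This fiber is semistable, so Proposition \ref{prop:base} gives a class $M_K\preceq M$ on the base. Suppose that $K\not\subseteq K_i$. Then the fibers of $K_i$ have positive dimensional images in that base. By (F4) and semistability, these images have slope at most $\sigma$ for $M_K$. A covering subfamily with generically finite evaluation defines a field $K_\infty\subseteq K'\subsetneq K$. By Proposition \ref{prop:base}(2) its fiber has slope at most $\sigma$, hence equal to $\sigma$. This contradicts the choice of $K$, so $K=K_\infty$.

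Put $M'=M_{K_\infty}$. It has maximal nef dimension, by Proposition \ref{prop:base}(2) and the minimality of $\sigma$. By the same proposition and (F4), $(Y',M')$ is a base.
\end{step}

\begin{step}\label{step:descend}
\emph{Let $N$ be pseudo-effective on a spreading $\sY$ of $Y$, with $N|_Y\in\sS(M)$. Then on an alteration $N\equiv D+N'$, where $D$ is effective, $N'$ is pseudo-effective on a spreading of $Y'$, and $N'|_{Y'}\in\sS(M')$.}

Enlarge $\sY$ so that $\sV$ spreads to a finite cover of it, and apply Proposition \ref{prop:subtract}. On a smooth alteration, subtract from $N$ the non-exceptional pull-back of the resulting divisor. We obtain a pseudo-effective class $N_1$. A general complete intersection curve of $G$ avoids any given codimension two subset of $\sY$. So $N_1$ has degree zero on all conjugates of such curves.

Choose a minimal $K\supseteq K_\infty$ such that, on some alteration, $N_1$ is numerically the sum of an effective divisor and a pseudo-effective class $N'$ from the base of $K$. If $K\not\subseteq K_i$, then the above curves in the fibers of $K_i$ map to a covering family of $N'$-trivial curves. Lemma \ref{lem:trivial} then contradicts the minimality of $K$. So $K=K_\infty$. Averaging over the Galois group of a normal closure, we can take $N'$ on a spreading of $Y'$.

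The subtracted divisors are positive combinations of effective Cartier divisors that are small on $Y$. So the pull-back of $N'|_{Y'}$ lies in $\sS(M)$. As this subspace is rational, Proposition \ref{prop:base}(3) gives $N'|_{Y'}\in\sS(M')$.
\end{step}

Step \ref{step:descend} also applies to the nef reduction $X\dashrightarrow Y_1$. There Proposition \ref{prop:subtract} is not needed, because $N$ is numerically trivial on the fiber. Starting from $Y_1$ and iterating, we reach a base $(Z,M)$ such that $M$ is big or $Z$ is a point.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

All hypotheses and conclusions are invariant under extension of algebraically closed fields. Note also that a rational class which is numerically equivalent to an effective $\bR$-divisor on a smooth variety is numerically equivalent to an effective $\bQ$-divisor.

\begin{proof}[Proof of point \eqref{itm:num}]
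Enlarge $k$, and apply Theorem \ref{thm:structure} with $k_0=k$ to $N=L-\epsilon A_Z$, where $A_Z$ is ample on $Z$ and $0<\epsilon\ll1$. As $N_Z+\epsilon A_Z$ is big on a model of $Z$, we get $\pi^*L\equiv D$ for an alteration $\pi$ and an effective $\bQ$-divisor $D$. We can specialize $\pi$ and $D$ to the original field.

If $X$ is $\bQ$-factorial, then $L\equiv\pi_*D/\deg\pi$. Over $\Fp$, numerically trivial line bundles are torsion, so $L\sim_\bQ\pi_*D/\deg\pi$.
\end{proof}

\begin{proof}[Proof of points \eqref{itm:nv} and \eqref{itm:cp}]
Put $L=K_X+\Delta$. Passing to the mobile part of a multiple, we may assume that $|H|$ is free; for point \eqref{itm:nv} take $H=0$. It suffices to show that $L-\epsilon H$ is $\bQ$-effective for some $\epsilon>0$.

Spread the data to $h:\sX\to S$ over $\Fp$, with $H$ still free on a model. Let $s=\dim S$, and let $A_S$ be very ample on $S$. Extend $L$ to a $\bQ$-Cartier divisor $\mathcal L\ge K_\sX+\Delta+(s+2)A_S$. Now extend scalars to an uncountable $k_0$, and replace $k$ by $\overline{k_0(S)}$.

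We claim that if $J$ is a nef class on an alteration of $\sX$ and $J|_X\preceq L$, then $J\preceq\mathcal L$. Choose $\Lambda=K_\sX+\Delta_1$ as in \eqref{eq:trace}, very close to $K_\sX+\Delta+A/r$. Suppose that $\sE_m(tA_S)$ is generically generated. By \eqref{eq:trace} and Castelnuovo--Mumford regularity, so is $\sE_m(t'A_S)$ for every integer $t'>\frac{m-1}mt+s$. Hence $\sE_m(m(s+1)A_S)$ is generically generated. This is the argument of \cite{PS14,Eji24}. It follows that
\[
\vol(\mathcal L+2A/r)\ge\vol(\Lambda+(s+2)A_S)\ge c\vol(\Lambda|_X)\ge c'r^{\nu-n}.
\]
On the other hand, sections of $m(\mathcal L+J+2A/r)$ vanish to order $O(m)$ along a very general fiber of $h$, uniformly in $r$. So the volume of this class is at most a constant times its volume on the fiber, which is $O(r^{\nu-n})$. By (F2), $J\le C(\mathcal L+2A/r)$ with $C$ independent of $r$. This proves the claim.

Let $Z$ be as in Theorem \ref{thm:structure}, and let $A_{\mathcal Z}$ be ample on a spreading of $Z$. By the claim, $N=\mathcal L-\epsilon(H+A_{\mathcal Z})$ is pseudo-effective for a small rational $\epsilon>0$. Theorem \ref{thm:structure} shows that $\mathcal L-\epsilon H$ is numerically equivalent to an effective $\bQ$-divisor on an alteration of $\sX$.

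Specialize back to $\Fp$. There numerical equivalence is $\bQ$-linear equivalence, so $\mathcal L-\epsilon H$ is $\bQ$-effective. Restricting to the generic fiber of $h$ concludes the proof.
\end{proof}

\begin{proof}[Proof of point \eqref{itm:alb}]
Put $L=K_X+\Delta$. We may assume that $k$ is uncountable and $\Alb(X)\ne0$; then $\nu<n$. Let $f:X\dashrightarrow Y$ be the fibration in the Stein factorization of the Albanese morphism, with $Y$ chosen to flatten $f$.

Choose $\mathcal P\in\operatorname{Pic}^0(\Alb(X))$ generating a dense subgroup. Let $\widehat X$ and $\widehat Y$ be the bundles $\mathbb P(\sO\oplus\mathcal P)$ over $X$ and $Y$, with tautological class $\xi$. Then $\xi$ is nef and $\xi^2\equiv0$. A moving $\xi$-trivial curve of $\widehat Y$ would avoid both distinguished sections, so $\mathcal P$ would be trivial on it. This is excluded by the choice of $\mathcal P$. So $\xi$ has maximal nef dimension on $\widehat Y$.

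The pair $(\widehat X,\Delta)$ is strongly $F$-regular, and $L+\xi-(K_{\widehat X}+\Delta)\equiv3\xi$ is nef. Apply Theorem \ref{thm:balanced} to $L+\xi$, with $M=\xi$ and the degree function $\xi\cdot L^\nu A^{n-\nu-1}$. We get
\[
f^*K_Y\cdot L^\nu A^{n-\nu-1}=0.
\]
By (F1), the mobile part of any $|mK_Y|$ is $\preceq L$. By point \eqref{itm:cp} it is zero, since $\kappa(L)=0$. Hence $\kappa(K_Y)\le0$.

The Albanese morphism of $Y$ is generically finite. As $\kappa(K_Y)\le0$, it is separable onto its image \cite[Proposition 1.4]{HPZ19}. So the one-forms of $\Alb(Y)$ generically generate $\Omega_Y$. Their pull-back is injective \cite[Th\'eor\`eme 4]{Ser58}. Since $h^0(K_Y)\le1$, it follows that $\dim\Alb(Y)=\dim Y$. So $Y$ maps onto $\Alb(Y)$, and therefore onto $\Alb(X)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:abelian}]
We have $b_1(X)=2\dim\Alb(X)$, so the inequality follows from Theorem \ref{thm:smooth}. If equality holds, the Albanese morphism is generically finite, hence birational by \cite[Theorem 0.3]{HPZ19}. Then $K_X$ is an effective divisor whose support is the exceptional locus. Being nef, it is zero. So the Albanese morphism is an isomorphism. The converse is clear.
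\end{proof}

\end{document}
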